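\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Linkages in graphs of large connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(k)$ be the smallest integer such that every $f(k)$-connected graph is
$k$-linked. It is known that $3k-2\le f(k)\le 10k$, where the upper bound is due to
Thomas and Wollan. We show that $f(k)=(3+o(1))k$. More precisely, if $\eps>0$ and $k$
is large, then every $(2+\eps)k$-connected graph of minimum degree at least
$(3+\eps)k$ is $k$-linked. Neither the $2$ nor the $3$ can be replaced by a smaller
constant.
\end{abstract}
\maketitle

\section{Introduction}

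A graph on at least $2k$ vertices is \emph{$k$-linked} if for all distinct vertices
$s_1,\dots,s_k$, $t_1,\dots,t_k$ it contains disjoint paths $P_1,\dots,P_k$ such that
$P_i$ joins $s_i$ to~$t_i$. A classical theorem of Jung~\cite{Jung} and of Larman and
Mani~\cite{LM} states that for every $k$ there is a smallest $f(k)$ such that every
$f(k)$-connected graph is $k$-linked. The work of Robertson and Seymour~\cite{RS}
yields $f(k)=O(k\sqrt{\log k})$, and Bollob\'as and Thomason~\cite{BT} obtained the
first linear bound, $f(k)\le 22k$. This was improved to $12k$ by Kawarabayashi,
Kostochka and Yu~\cite{KKY} and to $10k$ by Thomas and Wollan~\cite{TW}. We know of no
better general bound.

Thomassen~\cite{Th} conjectured that connectivity $2k+2$ suffices. A well-known example
shows that this is false: delete $k$ independent edges $s_it_i$ from $K_{3k-1}$. The
resulting graph is $(3k-3)$-connected, but each $P_i$ would need one of the $k-1$
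remaining vertices. So $f(k)\ge 3k-2$, and the following problem remained.

\begin{problem}\label{prob}
Determine the asymptotic value of $f(k)$.
\end{problem}

Our main result solves Problem~\ref{prob}. It also shows that the factor $3$ is
needed only for the degrees.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a $k_0$ such that for all $k\ge k_0$ every
$(2+\eps)k$-connected graph of minimum degree at least $(3+\eps)k$ is $k$-linked.
In particular, $f(k)=(3+o(1))k$.
\end{thm}

The above example shows that the degree condition is asymptotically best possible. So
is the connectivity condition, since every $k$-linked graph is $(2k-1)$-connected.
Our argument does not decide whether $f(k)=3k-2$ for large~$k$.

The proof builds on the method which K\"uhn, Osthus and Young~\cite{KOY} used to find
subdivisions in digraphs of large outdegree. They repeatedly apply Menger's theorem
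and pass to one side of a small separator, which hardly affects the degrees. When this
process stops, the remaining digraph contains many disjoint short paths between
suitable vertices, and these can be selected greedily. We run such a process while
moving the vertices $s_i,t_i$ along with the separators, as is done in~\cite{RS,BT,TW}.
The outcome is Lemma~\ref{lem:main}, which provides a well connected set of $O(k)$
vertices in which many vertices retain almost their full degree. For such a vertex $v$
we can route almost all the $s_i$ and $t_i$ to neighbours of~$v$, leaving more than $k$
neighbours unused. This surplus pays for the $k$ copies of $v$ needed to join up the
pairs, and so we obtain a fractional linkage. We round it to a linkage of almost all
pairs, and join the others greedily by short paths.

Some further ingredients have precedents. Lemmas~\ref{lem:bounded}
and~\ref{lem:folner} belong to a family of results which find either a dense minor or
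a small dense subgraph, see~\cite{NPS,DP}. One step in Lemma~\ref{lem:main} adapts
Mader's argument~\cite{Mader} for finding highly connected subgraphs. The rounding
follows the approach of Haxell and R\"odl~\cite{HR}, and setting aside a reservoir for
the last paths is an idea from~\cite{RRS}.

\section{The main lemma}

We begin with some notation. For disjoint vertex sets $A,B$ we write $e(A,B)$ for the
number of edges between them. If $w$ is a function on vertices, then
$w(A):=\sum_{v\in A}w(v)$. The classes of a partition may be empty. Throughout, $k$ is
sufficiently large compared with all constants, and $a\ll b$ means that $a$ is
sufficiently small in terms of~$b$. Call a graph \emph{sparse} if all its minors have
average degree less than $30k$.

Apart from the max-flow min-cut theorem, the integrality of flows and Szemer\'edi's
regularity lemma~\cite{Sz}, we need two results. The first is obtained by combining the
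lemma on dense minors in~\cite{BT} with the linkage theorem proved there.

\begin{thm}[\textbf{Bollob\'as and Thomason~\cite{BT}}]\label{thm:BT}
Every $2k$-connected graph which is not sparse is $k$-linked.
\end{thm}

A \emph{fractional matching} in a hypergraph is a nonnegative weighting of its edges
such that the edges containing any given vertex have total weight at most~$1$.

\begin{thm}[\textbf{Kahn~\cite{Kahn}}]\label{thm:Kahn}
For all $r,\zeta>0$ there is an $\alpha>0$ with the following property. Suppose that a
hypergraph with edges of size at most $r$ has a fractional matching of total weight $w$
in which the edges containing any two given vertices have total weight at
most~$\alpha$. Then it has a matching of size at least $(1-\zeta)w$.
\end{thm}

Our first two lemmas find sets of order $O(k)$ with small boundary in sparse graphs.

\begin{lemma}\label{lem:bounded}
For all $0<\theta\le 1\le\Delta$ there is an $L$ such that every nonempty sparse graph
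$H$ of maximum degree at most $\Delta k$ has a nonempty vertex set $P$ such that
$|P|\le Lk$, the radius of $H[P]$ is at most $L$, and $e(P,V(H)\sm P)\le\theta k|P|$.
\end{lemma}

\begin{proof}
Let $s$ be a large integer and put
\[
\alpha:=s^{-1/2},\qquad j:=\lceil\log^2 s\rceil,\qquad t:=\lfloor s/(j+1)\rfloor,
\qquad L:=s^3.
\]
Call a nonempty set $P$ \emph{small} if $|P|\le Lk$ and $H[P]$ has radius at most~$L$.
Suppose that more than $\theta k|P|$ edges leave every small set~$P$. In particular,
$n:=|H|>\theta k$.

We choose disjoint connected sets of at most $s$ vertices, one after another. A vertex
is \emph{marked} if it has neighbours in at least $\alpha k$ of the sets chosen so far.
Each new set will be either \emph{rich}, that is, adjacent to at least $30k$ earlier
sets, or \emph{fresh}, that is, adjacent to at least $t\theta k/6$ unmarked vertices.
A vertex is counted for at most $2\alpha k$ fresh sets. So there can be at most
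$m:=\lceil 12\alpha n/(t\theta)\rceil$ fresh sets. Once we have $m$ rich sets,
contracting all sets gives a minor with at most $2m$ vertices and at least $30km$
edges, a contradiction. Thus it suffices to find a new set when fewer than $2m$ have
been chosen.

Delete the union $U$ of the chosen sets. Then repeatedly delete small sets $P$ which
send at most $\theta k|P|/3$ edges to the rest of the current graph. Each such step
reduces the number of edges between deleted and undeleted vertices by at least
$\theta k|P|/3$. So at most $(1+3\Delta/\theta)|U|\le(1+3\Delta/\theta)2ms<n$ vertices
are deleted. Let $H'$ be the remaining graph, fix $z_0\in V(H')$ and let $B_i$ be the
ball of radius $i$ about $z_0$ in~$H'$. All degrees in $H'$ exceed $\theta k/3$, and
$|B_{i+1}|\ge(1+\theta/(3\Delta))|B_i|$ whenever $B_i$ is small. Hence $|B_j|>Lk$.

Start with $T:=\{z_0\}$. As long as $T$ is not rich and some $z\in B_{j+1}$ has
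neighbours in at least $\alpha k/2$ chosen sets not adjacent to $T$, add a shortest
$z_0$--$z$ path of $H'$ to~$T$. There are at most $\lceil 60/\alpha\rceil$ steps, so
$|T|\le s$. If $T$ becomes rich we are done. Otherwise each marked vertex in $B_{j+1}$
has at least $\alpha k/2$ neighbours in the fewer than $30k$ chosen sets adjacent
to~$T$. So $B_{j+1}$ contains at most $60\Delta s^{3/2}k$ marked vertices.

We can now pick $z_1,\dots,z_t\in B_j$ such that each $z_i$ has at least $\theta k/6$
unmarked neighbours in $H'$ which are not adjacent to $z_1,\dots,z_{i-1}$. Indeed, at
most $61\Delta s^{3/2}k$ vertices of $B_{j+1}$ are to be avoided, and fewer than $Lk$
vertices have $\theta k/6$ neighbours among them. The union of shortest paths from
$z_0$ to $z_1,\dots,z_t$ in $H'$ is a fresh set.
\end{proof}

\begin{lemma}\label{lem:folner}
For all $0<\theta\le 1\le N$ there is an $L$ such that every sparse graph $H$ with
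$|H|\ge Lk$ has disjoint vertex sets $Q,K$ with $Nk\le|Q|\le Lk$, $|K|\le 30k$ and
$e(Q,V(H)\sm(Q\cup K))\le\theta k|Q|$.
\end{lemma}

\begin{proof}
Put $n:=|H|$ and $\sigma:=\theta/20$, and fix a rapidly increasing sequence
$1\le\Delta_1,\Delta_2,\dots$ of constants. The degrees in $H$ sum to less than $30kn$.
So for some $i\le\lceil30/\sigma\rceil$ the degrees lying in
$(\Delta_ik,\Delta_{i+1}k]$ sum to at most $\sigma kn$. Call a vertex \emph{low} if its
degree is at most $\Delta_ik$. Let $Z$ be the set of vertices of degree greater than
$\Delta_{i+1}k$, so $|Z|\le30n/\Delta_{i+1}$. Let $L'$ be the constant given by
Lemma~\ref{lem:bounded} for $\sigma$ and~$\Delta_i$.

We build a minor $J$ of $H$ on the vertex set $Z$, starting with no edges. Suppose that
some path on at most $2L'+1$ unused low vertices starts at a neighbour of $z\in Z$ and
ends at a vertex having at least $\sigma k$ neighbours in $Z\sm(N_J(z)\cup\{z\})$.
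Then we add the path to the branch set of $z$, declare its vertices used, and join $z$
to these neighbours in~$J$. As $H$ is sparse, this stops after at most $15|Z|/\sigma$
steps. Since $\Delta_{i+1}$ is large, at most $\sigma n/\Delta_i$ vertices are used.

At least $n/2$ vertices are low and unused. Partition them into \emph{parts} by
applying Lemma~\ref{lem:bounded} repeatedly. Then
$\sum_P e(P,V(H)\sm(P\cup Z))\le4\sigma kn$, where the sum is over all parts. Call a
part $P$ \emph{good} if $e(P,V(H)\sm(P\cup Z))\le16\sigma k|P|$. The good parts cover
at least $n/4$ vertices. If those good parts $P$ with $e(P,Z)\le\sigma k|P|$ cover at
least $n/8$ vertices, we let $K:=\emptyset$ and let $Q$ be a minimal union of such
parts with $|Q|\ge Nk$.

So suppose that the good parts with $e(P,Z)>\sigma k|P|$ cover at least $n/8$ vertices.
Order $Z$ so that for each $z$ the set $K_z$ consisting of $z$ and its later neighbours
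in $J$ has size at most $30k$. Each of the parts $P$ in question has more than
$\sigma k$ neighbours in~$Z$. Assign $P$ to the first $\lceil\sigma k\rceil$ of them.
If $P$ is assigned to $z$, then at most $\sigma k|P|$ edges go from $P$ to vertices
preceding~$z$. Moreover, since the construction of $J$ has stopped and $H[P]$ has radius
at most $L'$, each vertex of $P$ has fewer than $\sigma k$ neighbours in
$Z\sm(N_J(z)\cup\{z\})$. Hence $e(P,Z\sm K_z)\le2\sigma k|P|$. By averaging, the parts
assigned to some $z$ cover at least $\sigma kn/(8|Z|)\ge Nk$ vertices. Let $K:=K_z$
and let $Q$ be a minimal union of these parts with $|Q|\ge Nk$.
\end{proof}

From now on we fix $0<\eps\le1/10$ and put
\[
\delta:=\eps/100,\qquad \beta:=\delta\eps/100,\qquad \Lambda:=100/\eps,\qquad
D:=(3+\eps)k.
\]
We also fix an integer $R$ with $(1+\eps/4)^{R-2}\ge12/\delta^2$. Let $G=(V,E(G))$ be a
sparse $(2+\eps)k$-connected graph of minimum degree at least $D$, and let $X$ be a set
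of $2k$ vertices. Define \emph{capacities} by $c(v):=1$ for $v\in X$ and
$c(v):=1-\delta$ otherwise.

An \emph{$X$--$P$ path} is a path which starts in $X$ and meets $P$ precisely in its
last vertex. It may be trivial. Consider a nonnegative weighting of the $X$--$P$ paths
in which the paths containing any vertex $v$ have total weight at most $c(v)$. For
$v\in P$ let $y(v)$ be the weight of the paths ending at~$v$. We call $y$ a
\emph{partial feed} for $P$, and a \emph{feed} if $y(P)=2k$. Note that $y\le c$, and
that a feed equals $1$ on $X\cap P$. Given a feed $y$ for $P$ and a partition $(A,W,B)$
of $P$, we put
\[
\val(A,W,B):=y(A)+c(W)+\Lambda e(A,B)/k.
\]

\begin{prop}\label{prop:flow}
\begin{itemize}
\item[(a)] If $|P|\ge5k/2$, then for every partial feed $y'$ for $P$ there is a feed
$y\ge y'$ for~$P$.
\item[(b)] Let $y$ be a feed for $P$ and let $T\subseteq P$. Then there is a partial feed
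$y'$ for $T$ such that $y'(T)$ is the minimum of $\val(A,W,B)$ over all partitions of
$P$ with $T\subseteq A\cup W$, and such that all $v\in T$ satisfy
\[
y(v)\le y'(v)\le y(v)+\Lambda|N(v)\cap(P\sm T)|/k.
\]
\end{itemize}
\end{prop}

\begin{proof}
Augmenting a flow never decreases the amount which a vertex sends to the sink. A set $W$
with $c(W)<2k$ contains neither $X$ nor a set of $5k/2$ vertices, and $G-W$ is connected.
So (a) follows from the max-flow min-cut theorem. For (b), consider the network on
$G[P]$ with supplies $y$, vertex capacities $c$ and edge capacities $\Lambda/k$, in
which flow is absorbed as soon as it reaches~$T$. Augment the flow which absorbs just the
supplies in $T$ to a maximum flow, and use it to extend the paths defining~$y$.
\end{proof}

A \emph{piece} is a triple $(Q,K,y)$, where $Q\subseteq V\sm X$ and $K$ are disjoint,
$|Q|\ge k/2$, and $y$ is a feed for $P:=Q\cup K$. Put $b(v):=c(v)$ for $v\in K$ and
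$b(v):=\Lambda|N(v)\sm P|/k$ for $v\in Q$. The \emph{deficit} of the piece is
$\sum_{v\in P}\max\{b(v)-y(v),0\}$. It measures how far $y$ is from saturating the
boundary of~$Q$. Given a constant $L\ge1$, define the nonincreasing function
\[
\rho(x):=\begin{cases}\beta(2k-x/L)&\text{if }x\le Lk,\\ 0&\text{if }x>Lk.\end{cases}
\]
A piece is \emph{admissible} if its deficit is at most $\rho(|P|)$. The next lemma is
our version of the iteration in~\cite{KOY}: a small separator would allow us to pass to
a smaller admissible piece.

\begin{lemma}\label{lem:piece}
For every $L\ge1$ there is an admissible piece $(Q,K,y)$ such that, with $P:=Q\cup K$,
\begin{itemize}
\item[(a)] $|K|\le(2+\eps/10)k$ and each vertex of $Q$ has at most $k/\Lambda$
neighbours outside~$P$,
\item[(b)] every partition $(A,W,B)$ of $P$ with $|A\cap Q|\ge k/2$ satisfies
\[
\val(A,W,B)\ge2k+\rho(|A\cup W|)-\rho(|P|),
\]
\item[(c)] if $|P|\le Lk$, then each vertex of $K$ has at least $\beta k/(L\Lambda)$
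neighbours in~$Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The piece with $Q=V\sm X$ and $K=X$ has deficit~$0$. So we can choose an admissible
piece with $|P|$ minimum. We have $b(P)\le(2+2\beta)k$, which gives the bound on $|K|$.
It also shows that some vertex of $Q$ has at most $6k/\Lambda$ neighbours outside $P$,
so $|P|\ge3k$. Move all $v\in Q$ with $b(v)>c(v)$ to~$K$. This does not increase the
deficit. So the bound on $|K|$ persists, and hence so does $|Q|\ge k/2$. Now (a) holds.
Let $u$ denote the deficit.

Consider any partition $(A,W,B)$ of $P$. Put $T:=A\cup W$ and $Q':=A\cap Q$, let $y'$
be given by Proposition~\ref{prop:flow}(b), and let $b'$ be defined with respect to
$Q'$ and $K':=T\sm Q'$. For $v\in A$ the bounds on $y'(v)$ give
\[
\max\{b'(v)-y'(v),0\}\le\max\{b(v)-y(v),0\}+\big(y(v)+\Lambda|N(v)\cap B|/k-y'(v)\big),
\]
while for $v\in W$ the left hand side equals $c(v)-y'(v)$. Thus if $|T|\ge5k/2$, then by
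Proposition~\ref{prop:flow}(a) there is a feed for $T$ whose deficit with respect to
$Q',K'$ is at most
\begin{equation}\label{eq:deficit}
u+\val(A,W,B)-y'(T).
\end{equation}

Now suppose that $(A,W,B)$ violates~(b). Then $B\neq\emptyset$, since otherwise
$\val(A,W,B)\ge y(P)=2k$. Also $e(A,B)\le3k^2/\Lambda$, so some vertex of $A\cap Q$ has
at least $D-7k/\Lambda\ge3k$ neighbours in~$T$. If $y'(T)=2k$, then
(\ref{eq:deficit}) is less than $\rho(|T|)$ and we have a smaller admissible piece. So
$y'(T)<2k$. Let $(A^*,W^*,B^*)$ be a partition attaining the minimum in
Proposition~\ref{prop:flow}(b). Then $B^*\neq\emptyset$, and for this partition
(\ref{eq:deficit}) is at most~$u$. As before, the new set $K'$ has size at most
$(2+\eps/10)k$, so the new set $Q'$ has size at least $k/2$. Again we have a smaller
admissible piece. This proves~(b).

Finally, delete a vertex $x$ from $K$ and extend the restriction of $y$ to a feed for
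$P\sm\{x\}$. The deficit increases by at most $\Lambda|N(x)\cap Q|/k$, while $\rho$
increases by $\beta/L$ if $|P|\le Lk$. So (c) follows from the minimality of~$|P|$.
\end{proof}

The piece in Lemma~\ref{lem:piece} may be very large. In this case we use
Lemma~\ref{lem:folner} to find a suitable set of order $O(k)$ inside it.

\begin{lemma}\label{lem:main}
There is a constant $C$, depending only on $\eps$, such that we can find a set $P$ with
$|P|\le Ck$, a feed $y$ for $P$, a number $\eta\in[1/C,1]$ and sets
$I_0\subseteq\dots\subseteq I_R\subseteq P\sm X$ with the following properties, where
$Y:=\{v\in P: y(v)\ge1-2\delta\}$.
\begin{itemize}
\item[(i)] Every partition $(A,W,B)$ of $P$ with $|W\sm X|\le\eta k$ satisfies
\[\min\{|A|,|B|\}\le Ce(A,B)/k.\]
\item[(ii)] $|I_0|\ge k/2$, and for all $j<R$ each vertex of $I_j$ has at least
$(3+\eps/2)k$ neighbours in $I_{j+1}\cup Y$.
\item[(iii)] Every partition $(A,W,B)$ of $P$ with $|A\cap I_R|\ge9k/10$ satisfies
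\[y(A)+c(W)+Ce(A,B)/k\ge2k-\delta\eta k/10.\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\gamma:=\delta\beta/100$ and $r:=\lceil20/\gamma\rceil$. Let $\ell_0:=10$ and choose
$\ell_1,\dots,\ell_r$, each sufficiently large compared with its predecessor and
$1/\eps$. Put $\theta:=\gamma/(2\ell_r)$. Let $L-30$ be the constant given by
Lemma~\ref{lem:folner} for the parameters $\theta/(2\Lambda)$ and
$N:=2\ell_r+100/\theta$, and let $C$ be large compared with~$L$. Let $(Q_0,K_0,y_0)$ be
the piece given by Lemma~\ref{lem:piece}. Put $P_0:=Q_0\cup K_0$ and write $\val_0$ for
the value of partitions of~$P_0$.

In both cases below we will have $P=Q\cup K$ and $\eta\le\beta/10$, each vertex of $Q$
will have at least $D-2k/\Lambda$ neighbours in $P$, and each vertex of $K$ will have at
least $10\eta k$ neighbours in~$Q$. When checking (i) we may assume that
$e(A,B)\le\eta k^2/\Lambda$, as $C$ is large. It then suffices to show that, possibly
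after exchanging $A$ and $B$,
\begin{equation}\label{eq:smallside}
|B\cap Q|<k/2\qquad\text{and}\qquad|(B\cup W)\cap K|\le(2+\eps/10)k.
\end{equation}
Indeed, in this case each vertex of $B\cap Q$ has at least $k/3$ neighbours in~$A$. So
$|B\cap Q|\le\eta k$, and hence each vertex of $B\cap K$ has at least $8\eta k$
neighbours in~$A$. Thus $|B|\le e(A,B)/(\eta k)$.

\medskip
\noindent{\bf Case 1.} $|P_0|\le Lk$.

\smallskip\noindent
Take $(Q,K,y):=(Q_0,K_0,y_0)$, $\eta:=\beta/(20L\Lambda)$ and $I_j:=Q$ for all~$j$.
Then (iii) follows from Lemma~\ref{lem:piece}(b). Since the deficit is at most
$2\beta k$, we have $|K\sm Y|\le2\beta k/\delta=\eps k/50$, which gives~(ii). For a
partition as in (i) we have
\[
\val(A,W,B)\le y(A)+|W\cap X|+2\eta k\le2k+2\eta k.
\]
If both $A$ and $B$ contained $k/2$ vertices of $Q$, then Lemma~\ref{lem:piece}(b) would
give $\val(A,W,B)\ge2k+\beta k/(2L)$. So (\ref{eq:smallside}) holds.

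\medskip
\noindent{\bf Case 2.} $|P_0|>Lk$.

\smallskip\noindent
A \emph{pair} $(Q,K)$ consists of disjoint sets $Q\subseteq Q_0$ and $K\subseteq P_0$.
Given a pair, write $P:=Q\cup K$, and put $a(v):=c(v)$ for $v\in K$ and
$a(v):=y_0(v)+\Lambda|N(v)\cap(P_0\sm P)|/k$ for $v\in Q$. Let
$h(Q,K):=a(P)=\val_0(Q,K,P_0\sm P)$. By Lemma~\ref{lem:piece}(b),
\begin{equation}\label{eq:slack}
h(Q,K)\ge(2+\beta)k\quad\text{whenever }|Q|\ge k/2\text{ and }|P|\le Lk.
\end{equation}
Let $\Psi$ be the continuous piecewise linear function which vanishes on $[0,\ell_0k]$,
satisfies $\Psi(\ell_ik)=i\gamma k/2$ for $i\le r$, and has slope $\theta$ beyond
$\ell_rk$. Its slope never exceeds $1/10$, and $10k\le\Psi(\ell_rk)\le11k$. Apply
Lemma~\ref{lem:folner} to $G[P_0]$ and move $Q\cap K_0$ to~$K$. This gives a pair with
$Nk\le|P|\le Lk$ and $h(Q,K)\le35k+\theta|P|/2<\Psi(|P|)$.

Among all pairs with $h(Q,K)<\Psi(|P|)$ choose one with $|P|$ minimum, and subject to
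this with $h:=h(Q,K)$ minimum. Then $\ell_0k<|P|\le Lk$ and $h<|P|/10$, so
$|Q|\ge|P|/2\ge5k$. Hence $h\ge2k$ by~(\ref{eq:slack}). So the largest $i\le r$ with
$|P|\ge\ell_ik$ is positive. Put $\ell:=\ell_{i-1}$ and note that
\begin{equation}\label{eq:ratio}
h\le11k+\theta|P|\le12|P|/\ell_i.
\end{equation}
We have $a(v)\le c(v)$ for all $v\in Q$, as otherwise we could move $v$ to~$K$. So each
vertex of $Q$ has at least $D-2k/\Lambda$ neighbours in~$P$. Each vertex of $K$ has at
least $k/(2\Lambda)$ neighbours in $Q$, as otherwise deleting it would reduce $h$ by more
than $1/10$. Put $\eta:=\beta/10$. Proposition~\ref{prop:flow}(b) and
Lemma~\ref{lem:piece}(b) give a feed $y$ for $P$ with $y\le a$.

For a partition $(A,W,B)$ of $P$ put $\iota:=c(W)+\Lambda e(A,B)/k$. Let $h_A$ be the
value of $h(\cdot,\cdot)$ at the pair $(A\cap Q,W\cup(A\cap K))$, and define $h_B$
similarly. Then $h_A\le a(A)+\iota$ and $h_B\le a(B)+\iota$. We claim that
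\begin{equation}\label{eq:large}
a(W\cup B)\le\iota+\gamma k\quad\text{whenever }|A\cup W|\ge\ell k\text{ and }\iota\le3k.
\end{equation}
This is clear if $B=\emptyset$. Otherwise the minimality of $|P|$ gives
\[
\Psi(|A\cup W|)\le h_A\le h-a(W\cup B)+\iota,
\]
so it suffices to show that $\Psi(|A\cup W|)\ge\Psi(|P|)-\gamma k$. This holds if $i<r$.
If $i=r$, then $\Psi(|A\cup W|)\ge\Psi(|P|)-\gamma k/2-\theta|B|$, and we are done unless
$|B|>\ell_rk$. But in that case, as $A\neq\emptyset$, minimality also gives
$h_B\ge10k+\theta(|B|-\ell_rk)$. Then $h_A+h_B>h+9k$, contradicting
$h_A+h_B\le h+2\iota$. This proves~(\ref{eq:large}).

To check (i), assume that $|A|\ge|B|$. We have $\iota\le|W\cap X|+2\eta k$ and
$a(W)\ge|W\cap X|$. So (\ref{eq:large}) gives $a(B)\le3\eta k$. Thus
$|B\cap K|\le4\eta k$ and $h_B\le2k+5\eta k$. Together with (\ref{eq:slack}) this
implies~(\ref{eq:smallside}).

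Next we define a set $Z$ of vertices which are close to the boundary of~$P$. Put
$\sigma:=\beta/(10\Lambda\ell)$ and $t:=\lceil10\ell/\beta\rceil$. Call $v\in P$
\emph{light} if it has at most $2\ell k$ neighbours in~$P$. Let
$Z_0:=\{v\in P:a(v)>\sigma\}$, so $K\subseteq Z_0$. Obtain $Z_{j+1}$ from $Z_j$ by adding
all vertices of $P$ with at least $\sigma k$ light neighbours in $Z_j$, and let $Z:=Z_t$.
Then $|Z|\le(1+2\ell/\sigma)^th/\sigma$. By (\ref{eq:ratio}) and the choice of $\ell_i$,
we may assume that $|Z|/|P|$ is as small as we like in terms of~$\eps$.

Let $F$ be obtained from $G[P]$ by deleting all edges inside~$Z$. Put $J_0:=P$ and let
$J_{j+1}$ consist of those vertices of $J_j$ which have at least $(3+\eps/2)k$ neighbours
in $F[J_j]$. Let $n_j:=|P\sm J_j|$. In $F$, each vertex of $P\sm J_j$ has at most $4k$
neighbours in $J_j$, while each vertex of $J_j\sm(J_{j+1}\cup Z)$ has at least $\eps k/4$
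neighbours in $P\sm J_j$. Hence $n_{j+1}\le(1+16/\eps)n_j+|Z|$, and so $n_{R+1}\le|P|/2$.
As $X\cap P\subseteq Y$, the sets $I_j:=J_{R+1-j}\sm X$ satisfy~(ii).

It remains to check~(iii). We may assume that $\iota<2k$ and, as $C$ is large, that
$e(A,B)\le\beta k^2/10$. If $|A\cup W|\ge\ell k$, then (\ref{eq:large}) gives
$2k-y(A)\le a(W\cup B)\le\iota+\gamma k$, as required. So suppose that
$|A\cup W|<\ell k$. We first note that $|A\sm Z|\ge k/2$. For otherwise $A$ contains
$2k/5$ vertices of $I_R\cap Z$. One of them has at most $\beta k$ neighbours in $B$, but it
has at least $3k$ neighbours in $P\sm Z$, while $|W|\le2.1k$.

Choose $j<t$ with $|A\cap(Z_{j+1}\sm Z_j)|\le\beta k/10$. A vertex of $A$ which is not
light has at least $\ell k$ neighbours in $B$, so there are at most $\beta k/10$ such
vertices. Let $Q':=A\sm Z_{j+1}$. Let $K'$ consist of $W$, of $A\cap(Z_{j+1}\sm Z_j)$ and
of those vertices of $A\cap Z_j$ which are not light. Each $v\in Q'$ satisfies
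$a(v)\le\sigma$ and has fewer than $\sigma k$ neighbours in $A\sm(Q'\cup K')$. Therefore
\[
h(Q',K')\le\iota+\sigma\ell k+\beta k/5+\Lambda\sigma\ell k<(2+\beta)k,
\]
contradicting~(\ref{eq:slack}).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We may assume that $\eps\le1/10$ and, by Theorem~\ref{thm:BT}, that our graph $G$ is
sparse. Let $X:=\{s_1,\dots,s_k,t_1,\dots,t_k\}$ and apply Lemma~\ref{lem:main}. Choose
further constants such that
\[
1/k\ll1/\Lambda'\ll1/M_0\ll\eps_1\ll d\ll\zeta\ll\xi\ll p\ll1/C,\delta.
\]

We first set aside a reservoir. By (i) and Menger's theorem, any two nonadjacent
vertices of $P$ are joined by at least $\eta k$ internally disjoint paths whose inner
vertices lie in $P\sm X$. At least half of these have at most $2C^2$ inner vertices. Call
such paths \emph{short}. Include each vertex of $P\sm X$ in a set $S$ independently with
probability~$p$. By the Chernoff bound, we can choose $S$ such that $|S|\le2pCk$ and any
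two nonadjacent vertices of $P$ are joined by at least $\xi k$ internally disjoint short
paths with all inner vertices in~$S$.

Apply the regularity lemma to $G[P\sm S]$. We obtain an exceptional set $V_0$ with
$|V_0|\le\eps_1|P|$ and $M\le M_0$ clusters of equal size $m\ge k/M_0$. Call two clusters
\emph{adjacent} if they form an $\eps_1$-regular pair of density at least~$d$. All but
at most $d|P|^2$ edges of $G[P\sm S]$ join adjacent clusters. Split $V_0$ and each cluster
into four \emph{atoms} according to membership of $Y$ and of~$I_0$.

The paths which define $y$ and end in $P\sm S$ form a flow in $G-S$. By the integrality
of flows, there are disjoint $X$--$(P\sm S)$ paths in $G-S$ such that the number of
paths ending in any atom $T$ differs from $y(T)$ by at most~$1$. Since $G-S$ is
$2k$-connected, we can augment them to $2k$ disjoint $X$--$(P\sm S)$ paths in $G-S$,
keeping all endvertices in $P\sm S$. This adds at most $|S|+4(M+1)\le3pCk$ paths. Let $E$
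be the set of the $2k$ endvertices in $P\sm S$, and let $s_i',t_i'\in E$ be the ends of
the paths starting at $s_i,t_i$. It suffices to link the pairs $s'_i,t'_i$ in $G[P]$.

Put $U:=P\sm(S\cup E)$ and note that $U\cap X=\emptyset$. The choice of $E$ gives
$|Y\sm E|\le5\delta k$. As $y\le1-\delta$ on $I_0$, it also gives
\begin{equation}\label{eq:I0}
|I_0\cap U|\ge\delta k/3.
\end{equation}
So by (ii), for all $j<R$,
\begin{equation}\label{eq:deg}
|N(v)\cap((I_{j+1}\cap U)\cup E)|\ge(3+\eps/3)k\quad\text{for all }v\in I_j.
\end{equation}
Put $\kappa:=1-\delta/4$. The following claim transfers (iii) from $y$ to~$E$.

\medskip
\noindent{\bf Claim.} {\it Let $(A,W,B)$ be a partition of $U\cup E$ with
$A\subseteq U$, $|A\cap I_{R-1}|\ge k/2$ and $e(A,B)\le2k^2/\Lambda'$. Then
$|W\cap E|+\kappa|W\cap U|\ge(2-\zeta)k$.}

\medskip
Suppose not, so $|W|\le2.01k$. Put $\zeta':=\zeta/(10C)$ and call a cluster \emph{big} if
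it contains at least $\zeta'm$ vertices of~$A$. Let $A'$ be the union of those big
clusters which are adjacent to a big cluster. Let $W'$ be the union of all other clusters
adjacent to a cluster in $A'$, and let $B'$ be the union of the remaining clusters. No
cluster in $W'$ is big. By regularity and the bound on $e(A,B)$, each cluster in
$A'\cup W'$ contains fewer than $\zeta'm$ vertices of~$B$. Hence
\begin{equation}\label{eq:cut}
|E\cap(A'\cup W')|+\kappa|U\cap W'|<(2-\zeta/2)k.
\end{equation}
At most $2\zeta'|P|$ vertices of $A$ lie outside big clusters. So some
$u\in A\cap I_{R-1}$ lies in a big cluster and is incident with at most $k/100$ edges of
$G[P\sm S]$ which go to $B$ or do not join adjacent clusters. By~(\ref{eq:deg}), $u$ has
at least $0.95k$ neighbours in $A\cap I_R$ which lie in clusters adjacent to its own. Thus
$|A'\cap I_R|\ge9k/10$.

Consider the partition $(A',W'\cup V_0\cup S,B')$ of $P$ and note that
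$e(A',B')\le d|P|^2$. If $|W'\sm X|\le\eta k/2$, then (i) gives $|B'|\le\zeta k/4$, which
contradicts~(\ref{eq:cut}). So $|W'\sm X|>\eta k/2$. By (iii) we have
$y(A')+c(W')\ge2k-\delta\eta k/5$. Since $|E\cap A'|\ge y(A')-4M$, the left hand side of
(\ref{eq:cut}) is at least
\[
y(A')-4M+c(W')+\tfrac34\delta|W'\sm X|>2k.
\]
This contradiction proves the claim.

\medskip
Now let $j\le R-2$ and $v\in I_j\cap U$. Put $N_v:=N(v)\cap I_{j+1}\cap U$ and
$E_v:=N(v)\cap E$. Consider the network in which each vertex of $E\sm E_v$ supplies at
most one unit, flow may enter only vertices of $U$, these have capacity $\kappa$, edges
have capacity $\Lambda'/k$, and flow is absorbed on reaching~$N_v$. A minimum cut
corresponds to a partition $(A,W,B)$ of $U\cup E$ with $A\subseteq U$, $E_v\subseteq W$
and $N_v\subseteq A\cup W$, and its capacity is
\[
|W\cap E|-|E_v|+\kappa|W\cap U|+\Lambda'e(A,B)/k.
\]
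If this were less than $(2-\zeta)k-|E_v|$, then (\ref{eq:deg}) would give
$|A\cap N_v|\ge k/2$, contradicting the claim. So there is an acyclic flow $\phi_{v,j}$
of value at least $(2-\zeta)k-|E_v|$. Define the \emph{load} $\omega_{v,j}(z)$ of
$z\in U$ to be the amount of flow entering $z$, plus $k$ if $z=v$.

We now show that some convex combination of the functions $\omega_{v,j}$ is at most $1$
everywhere on~$U$. By the minimax theorem, it suffices to find for each
$w:U\to[0,\infty)$ a pair $v,j$ with $\sum_zw(z)\omega_{v,j}(z)\le w(U)$. Let $w_j$ be the
minimum of $w$ on $I_j\cap U$, and suppose that it is attained at~$v$. The flow entering
$N_v$ is at most $2k-|E_v|$. So by (\ref{eq:deg}) the unused capacity in $N_v$ is at least
$\kappa(3+\eps/3)k-2k\ge(1+\eps/4)k$. Hence
\[
\sum_{z\in U}w(z)\omega_{v,j}(z)\le\kappa w(U)-(1+\eps/4)kw_{j+1}+kw_j.
\]
We are done if $w_j\le(1+\eps/4)w_{j+1}$ for some $j\le R-2$. Otherwise the choice of $R$
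and (\ref{eq:I0}) give $kw_{R-2}\le\delta^2kw_0/12\le\delta w(U)/4$, and we can take
$j=R-2$.

Let $\lambda$ be the probability distribution on the pairs $(v,j)$ given by this convex
combination. It selects any given vertex $v$ with probability at most $1/k$. For each
$i\le k$ perform the following experiment. Choose $(v,j)$ according to $\lambda$, and
then independently choose a path from each $x\in\{s_i',t_i'\}$. If $x\in E_v$, the path is
trivial. Otherwise it leaves $x$ along any given edge with probability equal to the flow
$\phi_{v,j}$ on that edge, and \emph{fails} with the remaining probability. It then
follows the flow until it reaches $N_v$, choosing each edge with probability proportional
to its flow. The path also fails if it enters a vertex receiving less than $\zeta/C$ units
of flow, or if it enters more than $q:=\lceil C/\zeta\rceil$ vertices. As $|U|\le Ck$,
for fixed $(v,j)$ each of the three kinds of failure affects at most $\zeta k$ of the
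vertices $x\in E$ in expectation.

If neither path fails, the \emph{outcome} is the set consisting of $i$, of $v$ and of the
vertices of $U$ on the two paths. Its vertices in $U$, together with $s_i'$ and $t_i'$,
induce a connected subgraph of~$G$. Give each possible outcome its probability as weight.
By the choice of $\lambda$, this is a fractional matching in a hypergraph on
$\{1,\dots,k\}\cup U$. Its total weight is at least $(1-3\zeta)k$, and its edges have size
at most $2q+2$.

Each step of a path which has not yet failed goes to a given vertex with probability at
most $\Lambda'C/(\zeta k)$. So, conditional on any initial segment, the probability that
a path goes on to visit a given vertex without failing is $O(1/k)$. Recall also that
$\lambda$ selects each vertex with probability at most $1/k$ and that all loads under
$\phi_{v,j}$ at vertices other than $v$ are at most~$1$. Thus the outcomes containing a
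given index $i$ and a given $z\in U$ have total weight $O(1/k)$. The same holds for the
outcomes containing two given vertices of $U$, whether these lie on the same path, on
different paths, or one of them plays the role of~$v$. Theorem~\ref{thm:Kahn} now yields
at least $(1-4\zeta)k$ disjoint outcomes. So we can link all but at most $4\zeta k$ of the
pairs $s_i',t_i'$ by disjoint paths whose inner vertices lie in~$U$.

We join the remaining pairs one at a time, by an edge if possible and otherwise by a short
path through~$S$. In total these paths use at most $8C^2\zeta k<\xi k$ vertices of $S$, so
there is always a short path available. Together with the $2k$ paths from $X$ to $E$, this
gives the required linkage. \qed

\end{document}
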